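\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\DD}{\mathcal{D}}
\newcommand{\HH}{H^{(2)}}
\newcommand{\BB}{b^{(2)}}
\newcommand{\bchi}{\overline{\chi}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\cd}{cd}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Ind}{Ind}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem{ques}[lemma]{Question}
\theoremstyle{definition}
\newtheorem{defn}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\newtheorem*{claim}{Claim}

\begin{document}
\title{The Hanna Neumann inequality and $\ell^2$-Betti numbers}
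\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that a torsion-free virtually free-by-cyclic group satisfies the strengthened Hanna Neumann inequality if and only if it contains no subgroup $\FF_n\rtimes\Z$ with $n\geq 2$. As an application we obtain the inequality for all torsion-free Kleinian groups of infinite covolume, for all $2$-free one-relator groups, and for all torsion-free hyperbolic groups which are locally quasiconvex and virtually compact special.
\end{abstract}
\maketitle

\section{Introduction}

A group is \emph{free-by-cyclic} if it has a free normal subgroup, of any rank, with quotient $\Z$. For a group $L$ we write $\bchi(L)=\BB_1(L)$ for the first $\ell^2$-Betti number. If $L$ is finitely generated, torsion-free and virtually free-by-cyclic, this is the reduced Euler characteristic $\max\{-\chi(L),0\}$. For the free group $\FF_n$ of rank $n\geq 1$ it equals $n-1$. We say that a group $G$ satisfies the \emph{Hanna Neumann inequality} if
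\[
\sum_{UgW\in U\backslash G/W}\bchi\,(U\cap gWg^{-1})\ \leq\ \bchi(U)\cdot\bchi(W)
\]
for all finitely generated subgroups $U$ and $W$ of $G$.

\begin{theorem}[Main theorem]\label{thm:main}
For a finitely generated torsion-free virtually free-by-cyclic group $G$ the following are equivalent:
\begin{enumerate}[font=\normalfont]
\item $G$ satisfies the Hanna Neumann inequality,
\item $G$ has no subgroup of the form $\FF_n\rtimes\Z$ with $n\geq 2$,
\item for every subgroup $L$ of $G$ the map $\HH_1(L)\to\HH_1(G)$ is injective.
\end{enumerate}
\end{theorem}

The map in (3) is explained in Section~\ref{sec:def}. Its source has coefficients in the operator algebra of $L$, not of $G$, so (3) does not force $\bchi(L)\leq\bchi(G)$.

\begin{rem}\label{rem:fg}
Finitely many terms of the inequality involve only a finitely generated subgroup of $G$. So (1) and (2) are equivalent even if $G$ is not finitely generated. Under (2) the groups $U\cap gWg^{-1}$ are finitely generated, by the results of Linton \cite{Li25} and Hruska \cite{Hr10} on relative quasiconvexity. We will not use this.
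\end{rem}

For free groups the inequality is the strengthened Hanna Neumann conjecture. It was proved by Friedman \cite{Fr15} and Mineyev \cite{Mi12}, and again by Jaikin-Zapirain \cite{Ja17}. Antol\'in and Jaikin-Zapirain \cite{AJ22} proved it for surface groups and opened the problem of extending it to further classes of groups. Brown and Kharlampovich \cite{BK23} treated hyperbolic limit groups. Fisher and Morales \cite{FM23} treated all limit groups, and those graphs of free groups with cyclic edge groups which are hyperbolic relative to virtually abelian subgroups. To our knowledge this is the state of the art. All these groups are assembled from free and abelian pieces along cyclic subgroups. This leaves out, for example, the fundamental group of any compact hyperbolic $3$-manifold with non-empty totally geodesic boundary. Theorem~\ref{thm:main} settles the problem for three classes in which cyclic splittings need not exist.

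\begin{theorem}\label{thm:app}
The Hanna Neumann inequality holds in
\begin{enumerate}[font=\normalfont]
\item every torsion-free Kleinian group of infinite covolume,
\item every one-relator group which is $2$-free, i.e.\ whose two-generator subgroups are free,
\item every torsion-free hyperbolic group which is locally quasiconvex and virtually compact special.
\end{enumerate}
\end{theorem}

The first two statements are sharp. The inequality fails in every torsion-free Kleinian group of finite covolume, and in every torsion-free hyperbolic one-relator group which is not $2$-free.

The earlier results beyond free groups rest on the \emph{$L^2$-Hall property} of \cite{AJ22}. It asks that every finitely generated subgroup $U$ be \emph{$L^2$-independent} in some finite index subgroup $G'$, which means that $H_1(U;\UU(G'))\to H_1(G';\UU(G'))$ is injective. We do not need this property, but we obtain it as a consequence.

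\begin{cor}\label{cor:hall}
Let $G$ satisfy the conditions of Theorem~\ref{thm:main}. Then every finitely generated separable subgroup is $L^2$-independent in a finite index subgroup of $G$. In particular the groups in Theorem~\ref{thm:app}(3) are $L^2$-Hall.
\end{cor}

The idea behind the implication (2)$\Rightarrow$(3) comes from the following theorem of Herrmann.

\begin{theorem}\cite[Theorem 1.1]{He18}\label{thm:herrmann}
Let $(M,R_+,R_-,\gamma)$ be a connected irreducible balanced sutured manifold with infinite fundamental group and with $\gamma$ and $R_\pm$ incompressible. Then $R_\pm$ have minimal complexity in their homology class if and only if $\HH_*(M,R_-)=0$.
\end{theorem}

Herrmann uses this passage from minimal complexity to the vanishing of relative $\ell^2$-homology to compute the $\ell^2$-homology of an infinite cyclic cover. We apply the same principle in the infinite cyclic cover of a free-by-cyclic group, to a subgroup of minimal rank that contains two far apart translates of a given subgroup. The role of Theorem~\ref{thm:herrmann} is played by its counterpart for free groups, which is due to Jaikin-Zapirain \cite{Ja24}. See \cite{JKS26} for related work on the complexity of splittings.

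The implication (3)$\Rightarrow$(1) holds in much greater generality.

\begin{theorem}\label{thm:general}
Let $G$ be a countable locally indicable group. If $\HH_1(L)\to\HH_1(G)$ is injective for every subgroup $L$, then $G$ satisfies the Hanna Neumann inequality.
\end{theorem}

Its proof follows \cite{Ja17,AJ22} in enlarging the coefficients by a field on which $G$ acts. We take this field from a wreath product, which removes all separability assumptions.

Our methods do not decide the following question.

\begin{ques}
Does Theorem~\ref{thm:app}(3) hold without the assumption that the group is virtually compact special?
\end{ques}

\subsection*{Outline of the content}
Section~\ref{sec:def} fixes the notation and states the results which we quote. Section~\ref{sec:basics} contains some lemmas on linear independence over operator algebras. Theorems~\ref{thm:general} and \ref{thm:main} are proved in Section~\ref{sec:proof}. In Section~\ref{sec:app} we deduce Theorem~\ref{thm:app} and Corollary~\ref{cor:hall}.

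\section{Definitions}\label{sec:def}

All groups are countable, and the trivial group counts as cyclic.

\subsection{Affiliated operators}
Our reference is \cite[Chapters 1 and 8]{Lu02}. We regard the group von Neumann algebra $\NN(G)$ as a subspace of $\ell^2(G)$ by taking Fourier coefficients. The algebra $\UU(G)$ of affiliated operators is the left and right Ore localization of $\NN(G)$ at the non-zero-divisors. So finitely many elements of $\UU(G)$ can be moved into $\NN(G)$ by multiplying them, on a side of our choice, by one element of $\NN(G)$ which is invertible in $\UU(G)$. We call this \emph{clearing denominators}.

For $L\leq G$ one has $\NN(L)\subset\NN(G)$ and $\UU(L)\subset\UU(G)$. Restricting the Fourier coefficients to $L$ defines the conditional expectation $E_L\colon\NN(G)\to\NN(L)$. It is a map of $\NN(L)$-bimodules, and we apply it to matrices entrywise. Clearing denominators and comparing supports shows that
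\begin{equation}\label{eq:linnell}
\UU(L)\otimes_{\Q L}\Q G\longrightarrow\UU(G)\quad\text{is injective.}
\end{equation}
This map is bijective if $L$ is normal of finite index.

Let $\DD(G)$ be the division closure of $\Q G$ in $\UU(G)$. A group is \emph{locally indicable} if each of its non-trivial finitely generated subgroups maps onto $\Z$. This property passes to subgroups and extensions.

\begin{theorem}\cite{JL20}\label{thm:atiyah}
If $G$ is locally indicable, then $\DD(G)$ is a division ring.
\end{theorem}

Suppose that $G=F\rtimes\langle t\rangle$ is locally indicable and $\langle t\rangle\cong\Z$. By \eqref{eq:linnell} the subring $R$ of $\DD(G)$ generated by $\DD(F)$ and $t^{\pm1}$ is the skew Laurent polynomial ring $\DD(F)[t^{\pm1}]$. It is a left and right principal ideal domain, and $\DD(G)$ is its Ore localization. Hence $\DD(G)$ and $\UU(G)$ are flat over $R$. Together with Shapiro's lemma this gives
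\begin{equation}\label{eq:shapiro}
H_k(G;R)=H_k(F;\DD(F)),\qquad H_k(G;\DD(G))=\DD(G)\otimes_R H_k(G;R).
\end{equation}

\subsection{$\ell^2$-Betti numbers}
We put $\HH_k(G)=H_k(G;\UU(G))$. The dimension of this left $\UU(G)$-module is $\BB_k(G)$. An inclusion $L\leq G$ induces a $\UU(L)$-linear map $\HH_k(L)\to\HH_k(G)$. If $G$ is locally indicable, then
\[
\HH_k(G)=\UU(G)\otimes_{\DD(G)}H_k(G;\DD(G)),\qquad \BB_k(G)=\dim_{\DD(G)}H_k(G;\DD(G)).
\]

\begin{defn}
A group $G$ is \emph{$\ell^2$-injective} if $\HH_1(L)\to\HH_1(G)$ is injective for every subgroup $L$.
\end{defn}

Let $I_G$ be the augmentation ideal of $\Q G$, and let $S$ be a ring containing $\Q G$. Then $H_1(G;S)$ is the kernel of $S\otimes_{\Q G}I_G\to S$. For $c=\sum_j s_j\otimes(h_j-1)$ in this kernel and $g\in G$ one has
\begin{equation}\label{eq:conj}
\sum_j gs_jg^{-1}\otimes(gh_jg^{-1}-1)=gc+g\Big(\sum_j s_j(h_j-1)\Big)\otimes(g^{-1}-1)=gc .
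\end{equation}
So conjugating a class by $g$ is the same as multiplying it by $g$.

\subsection{Subgroups of free groups}
The following theorem is the counterpart of Theorem~\ref{thm:herrmann} for free groups.

\begin{theorem}\cite[Corollary 1.2]{Ja24}\label{thm:jaikin}
Let $Z$ be a finitely generated subgroup of a free group $F$. If $Z$ lies in no subgroup of $F$ of smaller rank, then $H_1(Z;\DD(F))\to H_1(F;\DD(F))$ is injective.
\end{theorem}

By the Kurosh subgroup theorem, a free factor of $F$ meets every subgroup $Z$ in a free factor of $Z$. In particular every finitely generated subgroup lies in a smallest free factor, and this free factor is finitely generated. For a finitely generated $Z\leq F$ and a free factor $P$ of $F$ we define
\[
w(Z,P)=\sum_{ZfP\in Z\backslash F/P}\bchi\,(Z\cap fPf^{-1}).
\]

\begin{lemma}\label{lem:kurosh}
Only finitely many of the groups in this sum are non-trivial, and $w(Z,P)\leq\bchi(Z)$. If $P\leq P'$ are free factors of $F$, then $w(Z,P)\leq w(Z,P')$. If equality holds here, then every non-cyclic subgroup of $Z$ which is conjugate in $F$ into $P'$ is also conjugate into $P$.
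\end{lemma}
\begin{proof}
By Kurosh's theorem $Z=Z_1*\dots*Z_l*Y$, where the $Z_i$ are the non-trivial intersections for suitable representatives $f$. If $l\geq1$, then $\bchi(Z)=w(Z,P)+(l-1)+\rk Y$. So $w(Z,P)\leq\bchi(Z)$, and for non-cyclic $Z$ equality forces $Z=Z_1$. Now $P$ is a free factor of $P'$, and $w(Z,P)$ is the sum over the double cosets $ZfP'$ of the numbers $w(f^{-1}Zf\cap P',P)$, computed in $P'$. The remaining assertions follow by applying the first part to each summand.
\end{proof}

\subsection{Free-by-cyclic groups}
For $G=F\rtimes\langle t\rangle$ we write $\psi(f)=tft^{-1}$, and $\phi\colon G\to\Z$ denotes the projection.

\begin{theorem}\cite[Proposition 2.3]{FH99}\label{thm:fh}
Let $G=F\rtimes\langle t\rangle$ be finitely generated with $F$ free. There are finitely generated subgroups $A_0,C\leq F$ such that $\langle A_0,C\rangle=A_0*C$ contains $\psi(A_0)$, and $G$ is the HNN extension of $A_0*C$ along $\psi|_{A_0}$ with stable letter $t$.
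\end{theorem}

\begin{lemma}\label{lem:indicable}
A torsion-free virtually free-by-cyclic group is locally indicable. Each non-trivial finitely generated subgroup $L$ satisfies $\bchi(L)=-\chi(L)$ and $\BB_k(L)=0$ for $k\geq2$.
\end{lemma}
\begin{proof}
The group $L$ has a free-by-cyclic subgroup $L'$ of finite index. By Theorem~\ref{thm:fh}, $L'$ has a finite classifying space of dimension at most two and $\chi(L')=-\rk C\leq0$. Since $L$ is torsion-free, it is of type FP with $\cd L\leq2$, and
\[
1-b_1(L)+b_2(L)=\chi(L)=\chi(L')/[L:L']\leq0,
\]
see \cite[Chapters VIII and IX]{Br82}. Thus $b_1(L)\geq1$. By \eqref{eq:shapiro} we have $\BB_k(L')=0$ for $k\geq2$, and hence the same holds for $L$. The $\ell^2$-Euler characteristic formula gives $\bchi(L)=-\chi(L)$.
\end{proof}

\section{Basics of $\ell^2$-injective groups}\label{sec:basics}

In this section we show that free groups are $\ell^2$-injective. We also prove two criteria for linear independence which are used in Section~\ref{sec:proof}.

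\begin{lemma}\label{lem:free}
Free groups are $\ell^2$-injective. A group is $\ell^2$-injective if a normal subgroup of finite index is.
\end{lemma}
\begin{proof}
Let $L$ be a subgroup of a free group $F$, and let $C_1$ be the free $\Q F$-module of $1$-chains of a Cayley tree. The map $\HH_1(L)\to\HH_1(F)$ is a restriction of $\UU(L)\otimes_{\Q L}C_1\to\UU(F)\otimes_{\Q F}C_1$, which is injective by \eqref{eq:linnell}.

If $G'$ is normal of finite index in $G$, then $\HH_1(G')\to\HH_1(G)$ is bijective by Shapiro's lemma. The same holds for $L\cap G'$ in $L$. This proves the second statement.
\end{proof}

\begin{defn}
Let $L\leq G$. An $m\times n$ matrix $X$ over $\UU(G)$ is \emph{$L$-free} if $uX=0$ with $u\in\UU(L)^m$ implies $u=0$.
\end{defn}

Clearing denominators on the right does not affect this property.

\begin{lemma}\label{lem:gram}
For an $m\times n$ matrix $X$ over $\NN(G)$ the following are equivalent:
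\begin{enumerate}[font=\normalfont]
\item $X$ is $L$-free,
\item $E_L(XX^*)$ is invertible over $\UU(L)$,
\item the map $\ell^2(L)^m\to\ell^2(G)^n$, $\xi\mapsto\xi X$, is injective.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\xi\in\ell^2(L)^m$ we have $\|\xi X\|^2=\langle\xi E_L(XX^*),\xi\rangle$. So the map in (3) has the same kernel as the positive operator $E_L(XX^*)$. This kernel is $\ell^2(L)^mp$ for a projection $p\in M_m(\NN(L))$, and $E_L(XX^*)$ is invertible over $\UU(L)$ exactly if $p=0$. Thus (2) and (3) are equivalent. As $pX=0$, statement (1) implies (3). Clearing the denominators of $u$ on the left shows that (3) implies (1).
\end{proof}

The next lemma is a F\o lner argument of a standard kind.

\begin{lemma}\label{lem:folner}
Let $G=F\rtimes\langle t\rangle$, let $L$ be a subgroup containing $t$, and put $L_0=L\cap F$. Let $X$ be a $d\times c$ matrix over $\UU(F)[t^{\pm1}]$. Suppose that for every $n$ the matrix obtained by stacking $X,tX,\dots,t^{n-1}X$ is $L_0$-free. Then $X$ is $L$-free.
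\end{lemma}
\begin{proof}
After multiplying on the right we can assume $X=\sum_{i=0}^mt^iX_i$ with matrices $X_i$ over $\NN(F)$. Let $\mathcal X$ be the closure of $\ell^2(L)^dX$ in $\ell^2(G)^c$, and let $\mathcal X_n\subset\mathcal X$ be the closure of $\sum_{i=0}^{n-1}\ell^2(L_0)^dt^iX$. By Lemma~\ref{lem:gram} we have $\dim_{\NN(L_0)}\mathcal X_n=nd$.

Let $\Omega=G\times\{1,\dots,c\}$ index the standard basis of $\ell^2(G)^c$, and let $\Omega_j$ be the part where $\phi=j$. Each $L$-orbit in $\Omega$ meets each $\Omega_j$ in exactly one $L_0$-orbit. The space $\mathcal X_n$ is supported on $\Omega_0\cup\dots\cup\Omega_{n+m-1}$. If $p_n\leq p$ are the orthogonal projections onto $\mathcal X_n$ and $\mathcal X$, then
\[
nd=\sum_{j=0}^{n+m-1}\ \sum_{\omega\in L_0\backslash\Omega_j}\langle p_n\delta_\omega,\delta_\omega\rangle
\leq(n+m)\sum_{\omega\in L\backslash\Omega}\langle p\,\delta_\omega,\delta_\omega\rangle .
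\]
The last sum is $\dim_{\NN(L)}\mathcal X$. Letting $n\to\infty$ we get $\dim_{\NN(L)}\mathcal X\geq d$. By additivity of the dimension, $\xi\mapsto\xi X$ is injective on $\ell^2(L)^d$, and Lemma~\ref{lem:gram} applies.
\end{proof}

\section{Proof of the Main Theorem}\label{sec:proof}

\subsection{$\ell^2$-injective implies the inequality}
The inequality will follow from a statement about matrices.

\begin{prop}\label{prop:matrix}
Let $U,W$ be subgroups of a locally indicable group $G$. Let $g_1,\dots,g_l$ represent distinct double cosets in $U\backslash G/W$, and put $L_i=U\cap g_iWg_i^{-1}$. Consider matrices
\begin{gather*}
A\in M_{d\times n}(\DD(G)),\qquad B\in M_{e\times n}(\DD(G)),\\
X_i\in M_{m_i\times d}(\DD(U)),\qquad Y_i\in M_{m_i\times e}(\DD(W)).
\end{gather*}
Suppose that $A$ is $U$-free, that each $X_i$ is $L_i$-free, and that $X_iA=g_iY_iB$. Then $m_1+\dots+m_l\leq de$.
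\end{prop}
\begin{proof}
Let $\Lambda$ be the free abelian group, written multiplicatively, with basis $\{x_{gU}\}_{gU\in G/U}$. Put $\Gamma=\Lambda\rtimes G$. This group is locally indicable, so $\DD(\Gamma)$ and $\DD(\Lambda W)$ are division rings. The element $x=x_U$ commutes with $U$, and hence with $\UU(U)$.

\begin{claim}
If $v\in\DD(\Gamma)^d$ satisfies $vx^kA=0$ for $0\leq k<d$, then $v=0$.
\end{claim}
Let $K_j$ be the subspace of $\DD(\Gamma)^d$ defined by $vx^kA=0$ for $0\leq k<j$. These subspaces decrease, and $K_{j+1}=K_1\cap K_jx^{-1}$. So once two consecutive terms agree, the sequence is constant. As $\dim K_0=d$, we get $K_d=\bigcap_jK_j$. Thus $vx^kA=0$ for all $k\geq0$. We clear the denominators of $v$ on the left and those of $A$ on the right. Then $v$ has entries in $\NN(\Gamma)$, $A$ has entries in $\NN(G)$, and
\begin{equation}\label{eq:average}
v\cdot\frac1m\sum_{k=0}^{m-1}x^kAA^*x^{-k}=0\qquad\text{for all }m\geq1.
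\end{equation}
For $g\in G$ we have $x^kgx^{-k}=x^kx_{gU}^{-k}g$. This is $g$ if $g\in U$. For $g\notin U$ and $k\in\Z$ these elements of $\Gamma$ are pairwise distinct. Hence every $y\in\NN(G)$ satisfies
\[
\Big\|\frac1m\sum_{k=0}^{m-1}x^kyx^{-k}-E_U(y)\Big\|_2^2=\frac1m\,\|y-E_U(y)\|_2^2 .
\]
Letting $m\to\infty$ in \eqref{eq:average} gives $vE_U(AA^*)=0$. The matrix $E_U(AA^*)$ is invertible by Lemma~\ref{lem:gram}, so $v=0$.

\begin{claim}
If $u_i\in\UU(\Lambda W)^{m_i}$ and $\sum_iu_ig_i^{-1}X_i=0$, then all $u_i$ are zero.
\end{claim}
We clear denominators simultaneously for all $i$, so that the $u_i$ have entries in $\NN(\Lambda W)$ and the $X_i$ have entries in $\NN(U)$. The Fourier coefficients of $u_ig_i^{-1}X_i$ are supported on $\Lambda Wg_i^{-1}U$. These sets are pairwise disjoint, so each summand vanishes. The vector $u_i'=g_iu_ig_i^{-1}$ has entries in $\NN(\Gamma_i)$, where $\Gamma_i=\Lambda g_iWg_i^{-1}$, and it satisfies $u_i'X_i=0$. Since $\Gamma_i\cap U=L_i$, we obtain
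\[
0=E_{\Gamma_i}(u_i'X_iX_i^*)=u_i'E_{L_i}(X_iX_i^*).
\]
Lemma~\ref{lem:gram} now gives $u_i'=0$, which proves the second claim.

Suppose that $\sum_im_i>de$. The conditions
\[
\sum_iu_i\,(g_i^{-1}x^kg_i)\,Y_i=0\qquad(0\leq k<d)
\]
are $de$ linear equations over $\DD(\Lambda W)$ in $\sum_im_i$ unknowns. So they have a non-zero solution $(u_i)$. Put $v=\sum_iu_ig_i^{-1}X_i$. Since $x$ commutes with the entries of $X_i$, we have
\[
vx^kA=\sum_iu_ig_i^{-1}x^kX_iA=\sum_iu_i\,(g_i^{-1}x^kg_i)\,Y_iB=0
\]
for $0\leq k<d$. The first claim gives $v=0$, and this contradicts the second.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Let $U,W$ be finitely generated, and put $d=\bchi(U)$ and $e=\bchi(W)$. Take $g_i$ and $L_i$ as in Proposition~\ref{prop:matrix}, and integers $0\leq m_i\leq\bchi(L_i)$. It suffices to show $\sum_im_i\leq de$.

Choose bases of $H_1(U;\DD(U))$ and $H_1(W;\DD(W))$. Their images in $H_1(G;\DD(G))$ involve only finitely many members of a basis of this space. We write these images as the rows of matrices $A$ and $B$. The matrix $A$ is $U$-free because $G$ is $\ell^2$-injective.

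Choose $m_i$ linearly independent classes in $H_1(L_i;\DD(L_i))$. Since $L_i\leq U$, their images are the rows of $X_iA$ for a matrix $X_i$ over $\DD(U)$. Since $g_i^{-1}L_ig_i\leq W$, equation \eqref{eq:conj} shows that they are also the rows of $g_iY_iB$ for a matrix $Y_i$ over $\DD(W)$. By $\ell^2$-injectivity $X_iA$ is $L_i$-free, and hence so is $X_i$. Proposition~\ref{prop:matrix} finishes the proof.
\end{proof}

\subsection{No fibered subgroup implies $\ell^2$-injective}
Until the end of the proof of Theorem~\ref{thm:injective}, $G=F\rtimes\langle t\rangle$ is a finitely generated group with $F$ free, and $G$ has no subgroup $\FF_n\rtimes\Z$ with $n\geq2$. We put
\[
R=\DD(F)[t^{\pm1}],\qquad M=H_1(G;R)=H_1(F;\DD(F)).
\]
There are three steps.
\begin{enumerate}
\item We cut $F$ into two halves and show that a non-cyclic subgroup cannot cross many translates of the cut.
\item We use this and Theorem~\ref{thm:jaikin} to show that $M$ is a free $R$-module.
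\item We deduce $\ell^2$-injectivity from Lemma~\ref{lem:folner}.
\end{enumerate}
The arguments with free factors in the first step are of a familiar type, compare \cite{AW23,Li25}.

\begin{lemma}\label{lem:halves}
There is a splitting $F=F^-*_AF^+$ with the following properties, where $F_j^\pm=\psi^j(F^\pm)$.
\begin{enumerate}[font=\normalfont]
\item The groups $A$ and $F^+$ are free factors of $F$, and $A$ is finitely generated.
\item One has $F_j^-\leq F_{j+1}^-$ and $F_{j+1}^+\leq F_j^+$.
\item Every finitely generated subgroup of $F$ lies in $F_m^-\cap F_{-m}^+$ for some $m\geq0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Theorem~\ref{thm:fh}, $F$ is the fundamental group of a line of groups in which $\psi^{i-1}(A_0*C)$ and $\psi^i(A_0*C)$ are amalgamated along $\psi^i(A_0)$. Let $F^-$ be generated by the groups $\psi^i(A_0*C)$ with $i<0$. Then $A_0\leq F^-$ and
\[
F=F^-*C*\psi(C)*\psi^2(C)*\cdots.
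\]
Let $A$ be the smallest free factor of $F$ containing $A_0$. It is a free factor of $F^-$. We put $F^+=A*C*\psi(C)*\cdots$. This gives the splitting and (1). The free factor $F^+$ contains $\psi(A_0)$, and hence it contains the smallest free factor with this property, which is $\psi(A)$. So $\psi(F^+)\leq F^+$, and (2) follows. Finally $\psi^i(A_0*C)$ lies in $F_m^-\cap F_{-m}^+$ for $|i|<m$, which gives (3).
\end{proof}

\begin{lemma}\label{lem:height}
There is an $s\geq1$ such that no non-cyclic subgroup of $F$ is conjugate in $F$ both into $A$ and into $F_s^+$.
\end{lemma}
\begin{proof}
For $s\geq0$ let $\mathcal S_s$ be the set of non-cyclic subgroups of $F$ which are conjugate into $A$ and into $F_s^+$. A subgroup which fixes vertices of both types in the Bass--Serre tree of $F^-*_AF^+$ fixes an edge. So we may replace $A$ by $F^-$ in this definition, and it follows that $\psi^{-1}(\mathcal S_{s+1})\subset\mathcal S_s$.

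By Lemma~\ref{lem:kurosh} the non-negative integers $w(A,F_s^+)$ do not increase with $s$. Choose $s\geq1$ with $w(A,F_s^+)=w(A,F_{s+1}^+)$. The same lemma gives $\mathcal S_s=\mathcal S_{s+1}$. Hence $\psi^{-1}(\mathcal S_s)\subset\mathcal S_s$.

Suppose that $\mathcal S_s$ is not empty. Let $Q_1,\dots,Q_l$ be the non-cyclic groups $A\cap fF_s^+f^{-1}$, one for each double coset. They are finitely generated free factors of $F$, they belong to $\mathcal S_s$, and every member of $\mathcal S_s$ is conjugate into one of them. So each $\psi^{-1}(Q_i)$ is conjugate into some $Q_j$. By iterating we find $Q=Q_i$ and $g\in G$ with $\phi(g)\neq0$ and $gQg^{-1}\leq Q$. Both groups are free factors of $F$ of the same finite rank, so they are equal. Then $\langle Q,g\rangle=Q\rtimes\Z$ contradicts our assumption on $G$.
\end{proof}

\begin{prop}\label{prop:freemodule}
The $R$-module $M$ is finitely generated and free.
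\end{prop}
\begin{proof}
The module is finitely generated because $G$ is finitely generated and $R$ is Noetherian. Since $R$ is a principal ideal domain, it remains to show that $M$ is torsion-free.

We write $\DD=\DD(F)$. For $P\leq F$ let $M_P$ be the image of $H_1(P;\DD)$ in $M$. By \eqref{eq:conj} we have $tM_P=M_{\psi(P)}$. A torsion element generates a submodule $T$ of finite dimension over $\DD$. So $T\subset M_P$ for some finitely generated $P$, and
\[
T=t^kT\subset M_P\cap M_{\psi^k(P)}\qquad\text{for all }k.
\]
We will show that this intersection is zero for some $k$.

Let $r=\rk P$, and choose $m$ with $P\leq F_m^-\cap F_{-m}^+$. With $s$ from Lemma~\ref{lem:height} we put $k=2m+(2r+1)s$. Let $Z$ be a subgroup of minimal rank among the subgroups of $F$ which contain $P$ and $\psi^k(P)$. Then $\rk Z\leq2r$, and by Theorem~\ref{thm:jaikin}
\begin{equation}\label{eq:taut}
H_1(Z;\DD)\longrightarrow M\quad\text{is injective.}
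\end{equation}

The integers $w(Z,F_j^+)$ lie in $[0,2r]$ and do not increase with $j$. We consider them for the $2r+2$ values $j=m,m+s,\dots,k-m$. This yields an index $j$ with
\[
m\leq j\leq k-m\qquad\text{and}\qquad w(Z,F_j^+)=w(Z,F_{j+s}^+).
\]
Let $Z$ act on the Bass--Serre tree of $F=F_j^-*_{\psi^j(A)}F_j^+$. An edge stabilizer is conjugate into $\psi^j(A)\leq F_j^+$. If it were not cyclic, it would be conjugate into $F_{j+s}^+$ by Lemma~\ref{lem:kurosh}, and its image under $\psi^{-j}$ would contradict Lemma~\ref{lem:height}. So all edge stabilizers $Z_e$ are cyclic, and therefore $H_1(Z_e;\DD)=0$. The Mayer--Vietoris sequence shows that
\[
\bigoplus_vH_1(Z_v;\DD)\longrightarrow H_1(Z;\DD)
\]
is injective, where $v$ runs over representatives of the $Z$-orbits of vertices. Now $P\leq F_j^-$ and $\psi^k(P)\leq F_{k-m}^+\leq F_j^+$ fix vertices of different types. Hence the images of $H_1(P;\DD)$ and $H_1(\psi^k(P);\DD)$ in $H_1(Z;\DD)$ meet trivially. By \eqref{eq:taut} the same is true in $M$.
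\end{proof}

\begin{theorem}\label{thm:injective}
The group $G$ is $\ell^2$-injective.
\end{theorem}
\begin{proof}
We fix an isomorphism $M\cong R^c$. It identifies
\[
\HH_1(F)=\UU(F)\otimes_{\DD(F)}M\quad\text{with}\quad\UU(F)[t^{\pm1}]^c
\]
and $\HH_1(G)=\UU(G)\otimes_RM$ with $\UU(G)^c$. The map between them is the obvious one, so it is injective by \eqref{eq:linnell}. With Lemma~\ref{lem:free} we conclude that
\begin{equation}\label{eq:fiber}
\HH_1(L_0)\longrightarrow\HH_1(G)\quad\text{is injective for all }L_0\leq F.
\end{equation}

Now let $L$ be a subgroup with $\phi(L)\neq0$. The normal subgroup $G'=\phi^{-1}(\phi(L))$ has finite index and satisfies the same assumptions as $G$. The map $\HH_1(G')\to\HH_1(G)$ is bijective. So we can replace $G$ by $G'$ and assume $t\in L$.

Put $L_0=L\cap F$ and $R_L=\DD(L_0)[t^{\pm1}]$. By \eqref{eq:shapiro}, $H_1(L;\DD(L))$ has a basis which comes from $H_1(L;R_L)=H_1(L_0;\DD(L_0))$. Let $e_1,\dots,e_d\in H_1(L;R_L)$ represent finitely many members of this basis. Write their images in $M=R^c$ as the rows of a matrix $X$. We have to show that $X$ is $L$-free.

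The $e_j$ are independent over $R_L$. So the classes $t^ie_j$ are independent over $\DD(L_0)$, and therefore they are independent over $\UU(L_0)$ in $\HH_1(L_0)$. Their images are the rows of the matrices $t^iX$. By \eqref{eq:fiber} the hypothesis of Lemma~\ref{lem:folner} is satisfied, and $X$ is $L$-free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $U=\FF_n\rtimes\Z$ is a subgroup and $W=\FF_n$, then $\bchi(U)=0$ and $\bchi(U\cap W)=n-1$. So (1) implies (2). Theorem~\ref{thm:injective}, applied to a normal free-by-cyclic subgroup of finite index, and Lemma~\ref{lem:free} show that (2) implies (3). By Lemma~\ref{lem:indicable} and Theorem~\ref{thm:general}, (3) implies (1).
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Kleinian groups and one-relator groups}

\begin{proof}[Proof of Theorem~\ref{thm:app}(1)]
By Remark~\ref{rem:fg} we can assume that the group $G$ is finitely generated and non-trivial. The aspherical manifold $\mathbb H^3/G$ is not compact, so $\cd G\leq2$. Kielak and Linton proved that a finitely generated $3$-manifold group of rational cohomological dimension less than three is virtually free-by-cyclic \cite[Theorem 1.1]{KL24b}.

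Suppose that $L=\FF_n\rtimes\Z$ is a subgroup with $n\geq2$. A compact core of $\mathbb H^3/L$ is aspherical and has Euler characteristic zero, so its boundary consists of tori. Since $L$ is not elementary, these tori correspond to rank two cusps, and $L$ has finite covolume. Then so does $G$, a contradiction. Hence Theorem~\ref{thm:main} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:app}(2)]
A $2$-free group $G$ is torsion-free. We can assume that $G$ is finitely generated and not free. By Louder and Wilton \cite{LW22} its presentation complex $X$ has negative immersions. This means that a compact connected complex $Y$ which immerses in $X$ either has $\chi(Y)<0$ or reduces to a graph, and in the second case $\pi_1(Y)$ is free. Linton \cite{Li22} showed that $G$ is then hyperbolic and virtually compact special. Moreover $\cd G=2$, and $\BB_2(G)=0$ by \cite{DL07}. A group with these four properties is virtually free-by-cyclic \cite{KL24a}.

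Suppose that $L=\FF_n\rtimes\Z$ is a subgroup with $n\geq2$. Folding a combinatorial map from a finite complex with fundamental group $L$ gives an immersion $Y\to X$ with $\pi_1(Y)\cong L$. Then $\chi(Y)\geq\chi(L)=0$ and $L$ is not free, a contradiction. Hence Theorem~\ref{thm:main} applies.
\end{proof}

For the sharpness statements of the introduction, note that the inequality fails whenever a finitely generated subgroup $U$ with $\bchi(U)=0$ contains $\FF_2$. A lattice in $\mathrm{PSL}_2(\mathbb C)$ is such a group. So is a non-free subgroup $U=\langle a,b\rangle$ of a torsion-free hyperbolic one-relator group. Indeed, $U$ contains $\FF_2$ and is locally indicable, and a relation between $a$ and $b$ shows that $\dim\DD(U)\otimes_{\Q U}I_U\leq1$.

\subsection{Locally quasiconvex special groups}
We need three results. The first is that a hyperbolic virtually compact special group is virtually RFRS \cite{Ag08}. It also has a torsion-free finite index subgroup with a finite hierarchy of splittings over finitely generated subgroups, ending in trivial groups, and its quasiconvex subgroups are separable \cite{HW08}. The other two results are the following.

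\begin{theorem}\cite{FLS26}\label{thm:fls}
A finitely generated coherent virtually RFRS group $G$ with $\cd_\Q G\leq2$ is virtually free-by-cyclic.
\end{theorem}

\begin{theorem}\cite[Theorem 5.2]{Ki20}\label{thm:kielak}
Let $G$ be a non-trivial finitely generated RFRS group. Let $C_*$ be a finite complex of finitely generated free $\Q G$-modules whose homology with coefficients in $\DD(G)$ vanishes in degrees at most $q$. Then some finite index subgroup has the form $N\rtimes\langle t\rangle$, such that the homology of $C_*$ with coefficients in each of the Novikov rings $\Q N((t))$ and $\Q N((t^{-1}))$ vanishes in degrees at most $q$.
\end{theorem}

The next lemma uses the method of Fisher \cite{Fi24}.

\begin{lemma}\label{lem:fisher}
Let $G$ be a non-trivial virtually RFRS group with a finite classifying space, and suppose $\BB_k(G)=0$ for $k\geq p$. Then $G$ has a finite index subgroup $G'=N\rtimes\langle t\rangle$ such that
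\[
H^p(N;V)\cong H^{p+1}(G';\Ind_N^{G'}V),
\]
naturally in the $\Q N$-module $V$.
\end{lemma}
\begin{proof}
We can assume that $G$ is RFRS. We apply Theorem~\ref{thm:kielak} to the equivariant cochain complex of the universal cover of a finite classifying space, read from the top degree downwards. So the cohomology of $G'$ with coefficients in either Novikov ring vanishes in degrees at least $p$. The cochain complex splits in this range, and hence the same holds for all modules over these rings.

Let $V^+$ and $V^-$ be the modules of series $\sum_it^iv_i$ with $v_i\in V$ whose support is bounded below and above respectively. They are modules over the two Novikov rings. There is a short exact sequence
\[
0\longrightarrow\Ind_N^{G'}V\longrightarrow V^+\oplus V^-\longrightarrow\operatorname{Coind}_N^{G'}V\longrightarrow0 .
\]
The long exact sequence and Shapiro's lemma give the assertion.
\end{proof}

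\begin{prop}\label{prop:special}
A locally quasiconvex, virtually compact special hyperbolic group $G$ is virtually free-by-cyclic or finite.
\end{prop}
\begin{proof}
We pass to a torsion-free finite index subgroup with a hierarchy and use induction on its length. All finitely generated subgroups are hyperbolic, locally quasiconvex and virtually RFRS. In particular they are coherent. So we can assume that $G$ is non-trivial and splits with vertex groups, and hence edge groups, which are trivial or virtually free-by-cyclic. By Lemma~\ref{lem:indicable} and the Mayer--Vietoris sequence, $\cd G\leq3$ and $\BB_k(G)=0$ for $k\geq3$.

Lemma~\ref{lem:fisher} with $p=3$ gives a finite index subgroup $N\rtimes\Z$ with $\cd_\Q N\leq2$. By Theorem~\ref{thm:fls} and Lemma~\ref{lem:indicable}, $\BB_2$ vanishes for every finitely generated subgroup of $N$. Hence $H_2(N;\DD(N))=0$, and \eqref{eq:shapiro} shows $\BB_2(G)=0$.

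We apply Lemma~\ref{lem:fisher} again, now with $p=2$. We obtain a new finite index subgroup $G'=N\rtimes\langle t\rangle$ for which the functor $H^2(N;-)=\Ext^1_{\Q N}(I_N,-)$ commutes with direct limits.

\begin{claim}
There is a finitely generated $N'\leq N$ such that every finitely generated one-ended $P\leq N$ has a finite index subgroup which is conjugate into $N'$.
\end{claim}
Let $h_1,h_2,\dots$ generate $N$. Let $\pi\colon\Phi\to I_N$ be the map from a free module which sends the $i$-th basis element to $h_i-1$, and let $S$ be its kernel. Write $\Phi=\Phi_n\oplus\Phi_n'$, where $\Phi_n$ is spanned by the first $n$ basis elements and $\Phi_n'$ by the others. Put $S_n=S\cap\Phi_n$. The direct limit of the modules $S/S_n$ is zero. So for some $n$ the extension class of $\pi$ vanishes in $\Ext^1(I_N,S/S_n)$, which means that $\Phi/S_n\to I_N$ splits. We have $\Phi/S_n=J\oplus\Phi_n'$, where $N'=\langle h_1,\dots,h_n\rangle$ and $J=\Q N\cdot I_{N'}$. The splitting gives derivations $\delta\colon N\to J$ and $\delta'\colon N\to\Phi_n'$ with
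\[
g-1=\delta(g)+\pi(\delta'(g))\qquad\text{for all }g\in N.
\]
Since $P$ is finitely generated and one-ended, $H^1(P;\Phi_n')=0$. So there is an $f\in\Phi_n'$ with $\delta'(g)=(g-1)f$ for all $g\in P$. The image of $1-\pi(f)$ in $\Q N/J=\Q[N/N']$ is then $P$-invariant, and it has augmentation one. Hence $P$ has a finite orbit in $N/N'$. This proves the claim.

Suppose that $N$ has a finitely generated one-ended subgroup $P$. We apply the claim to the groups $t^{-j}Pt^j$. This yields elements $g_j\in G'$ with $\phi(g_j)=j$ such that $g_jN'g_j^{-1}$ contains a finite index subgroup of $P$. The cosets $g_jN'$ are distinct, and any finitely many of these conjugates have infinite intersection. But the quasiconvex subgroup $N'$ has finite height \cite{GMRS98}, a contradiction.

By the theorems of Stallings and Grushko, $N$ is therefore locally free. The finitely presented group $G'$ is an HNN extension whose base and associated subgroups are finitely generated subgroups of $N$ \cite{BS78}. So $\cd G'\leq2$, and Theorem~\ref{thm:fls} completes the induction.
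\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:app}(3)]
An infinite quasiconvex subgroup of a hyperbolic group has finite index in its normalizer. So a locally quasiconvex hyperbolic group has no subgroup $\FF_n\rtimes\Z$ with $n\geq2$. The statement follows from Proposition~\ref{prop:special} and Theorem~\ref{thm:main}.
\end{proof}

\subsection{The $L^2$-Hall property}

\begin{proof}[Proof of Corollary~\ref{cor:hall}]
Let $U$ be finitely generated and separable. Choose finite index subgroups $G_1\geq G_2\geq\cdots$ with intersection $U$. A basis of $H_1(U;\DD(U))$ identifies $H_1(U;\UU(G))$ with $\UU(G)^d$. The map to $H_1(G_i;\UU(G))$ is given by a matrix over $\DD(G_i)$. So its kernel is $\UU(G)^dp_i$ for a projection $p_i\in M_d(\NN(G_i))$, and the trace of $p_i$ is an integer.

These kernels decrease with $i$. Hence $p_i=p$ is constant for large $i$. The Fourier coefficients of $p$ are supported on $\bigcap_iG_i=U$, so $p\in M_d(\NN(U))$. The rows of $p$ lie in the kernel of $\HH_1(U)\to\HH_1(G)$, which is zero by Theorem~\ref{thm:main}. Thus $U$ is $L^2$-independent in $G_i$ for large $i$. The last assertion follows because all finitely generated subgroups of the groups in Theorem~\ref{thm:app}(3) are separable.
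\end{proof}

\end{document}
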